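\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Bs}{Bs}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
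\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title{A Hermite--Minkowski theorem for $p$-adic analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, over a finite extension of $\bQ_p$, the finite \'etale covers of degree $n$ of a rigid space fall into finitely many isomorphism classes on any relatively compact part, and that the number of classes is $\exp(n^{1+o(1)})$. The proof rests on a form of almost purity which holds at finite level. As applications we characterize relative compactness in terms of covers and obtain a Montel theorem for $\bZ_p$-local systems.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the number of finite \'etale covers of given degree of a rigid space which need not be proper or algebraic. We start from the classical results. By the theorem of Hermite and Minkowski, a number field has finitely many extensions of degree $n$ unramified outside a given finite set of places. Harada--Hiranouchi \cite{HH} extended this to flat schemes of finite type over $\bZ$. Now let $K$ be a finite extension of $\bQ_p$. A variety over $K$ also has finitely many covers of degree $n$, since its fundamental group is topologically finitely generated (by the Riemann existence theorem and \cite[Theorem 7.4.1]{NSW}).

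For rigid spaces over $K$ the situation is different. The closed unit disc already has infinitely many covers of degree $p$, obtained by extracting a $p$-th root of $1+\varpi t^j$ for a uniformizer $\varpi$. For a smooth proper space, Scholze \cite{Sch13} proved that cohomology with finite coefficients is finite, and the fundamental group is expected to be topologically finitely generated. This question of Zavyalov is recorded by Achinger--H\"ubner--Lara--Stix \cite{AHLS}, who prove finite generation for the \emph{tame} fundamental group of any connected quasi-compact quasi-separated space. The covers of the disc above are wild, and they show that no such statement holds for all covers.

In coherent cohomology, what survives without properness is a statement about the restriction to a \emph{relatively compact} subspace (cf.\ \cite{Kiehl}). We ask whether the same is true for covers. Examples of relatively compact morphisms $f\colon U\to V$ (cf.\ Definition \ref{def:relcpt}) are the inclusion of a polydisc in a polydisc of strictly larger radii, the inclusion of a quasi-compact open in a partially proper space, and the identity of a proper space. Let $N_f(n)$ be the number of isomorphism classes of covers $f^*Y\to U$, where $Y$ runs over the covers of $V$ of degree $n$. Our main result is the following.

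\begin{thm}[Hermite--Minkowski]\label{thm:main}
Let $f\colon U\to V$ be a relatively compact morphism of rigid spaces over $K$, with $U\neq\emptyset$ and $\dim V=d<\infty$.
\begin{enumerate}[(1)]
\item $N_f(n)$ is finite for every $n$. There are constants $C_1,C_2>0$ such that for all large $n$
\[
C_1\,n\ \le\ \log N_f(n)\ \le\ C_2\,n(\log n)^{3d+6}.
\]
\item For every Zariski closed $Z\subset V$ and every $n$, the covers of degree $n$ of $V\setminus Z$ pull back to finitely many isomorphism classes of covers of $U\setminus f^{-1}(Z)$.
\end{enumerate}
\end{thm}

There is no assumption on the singularities or the reduction of $U$ and $V$, nor on the Galois groups or the ramification of the covers along the special fiber. The closest earlier results that we know are of two kinds. A cover of a disc splits over a smaller disc whose radius is bounded below in terms of the degree (cf.\ \cite{DR,Lut}). This treats a subdisc which shrinks as $n$ grows, whereas our $U$ is fixed. For abelian coefficients, finiteness properties of mod $p$ cohomology over a local field were found by Colmez--Dospinescu--Nizio{\l} \cite{CDN} in their work on the Drinfeld tower.

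Let us explain the proof. The classical argument has two ingredients:
\begin{enumerate}[(a)]
\item the discriminant is bounded in terms of the degree and the branch locus, and
\item a compactness argument leaves finitely many rings of integers of bounded discriminant.
\end{enumerate}
Let $A$ be a smooth affinoid algebra and $B$ a finite \'etale $A$-algebra. It is easy to bound the different of $B^\circ/A^\circ$ at the generic points of the special fiber. However $B^\circ$ is usually not projective over $A^\circ$, and a bound at generic points does not visibly control $B^\circ$ at the other points. A better invariant is the diagonal idempotent $e_B\in B\otimes_AB$. Over a perfectoid ring it is almost integral, by almost purity. We descend this to $A$ with a loss of about $n^2$, and this takes the place of (a).

\begin{thm}[Almost purity at finite level]\label{thm:purity}
Let $A$ be a small affinoid $K$-algebra (cf.\ Definition \ref{def:small}). There is an integer $c_0\geq1$ such that for every finite \'etale $A$-algebra $B$ of degree $n$,
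\[
p^{c(n)}e_B\in\operatorname{im}\bigl(B^\circ\otimes_{A^\circ}B^\circ\to B\otimes_AB\bigr),\qquad c(n):=2\lfloor\log_pn\rfloor+c_0 .
\]
\end{thm}

The use of the toric perfectoid cover and of its decomposition into monomials goes back to Faltings \cite{Fal} (cf.\ \cite{Sch13,BMS}). Descending a consequence of almost purity along this cover is also the method of \cite{Bha}.

For (b) we use the local compactness of $K$. We show that a cover is determined over $U$ by the traces of the monomials in $O((\log n)^2)$ well-chosen functions, and that these traces are determined to sufficient precision by short jets of the functions. Describing an extension by a few elements and their mixed traces is an idea of Ellenberg--Venkatesh \cite{EV} for number fields (cf.\ \cite{Cou,LOT}). The additional difficulty here is that the same functions must work at every point of $U$.

We now turn to applications. The first says that the hypothesis of Theorem \ref{thm:main} is the right one.

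\begin{thm}\label{thm:converse}
For a morphism $f\colon U\to V$ of affinoids over $K$, the following are equivalent: \textup{(i)} $f$ is inner (cf.\ Definition \ref{def:relcpt}); \textup{(ii)} $N_f(n)<\infty$ for all $n$; \textup{(iii)} $N_f(p)<\infty$.
\end{thm}

We also obtain a Montel theorem for $\bZ_p$-local systems (Corollary \ref{cor:montel}), and the Hermite--Minkowski property for Zariski open subsets of proper spaces over $K$ (Corollary \ref{cor:proper}).

We stress that we do \emph{not} settle Zavyalov's question. In fact its local form is false, so Theorem \ref{thm:main} cannot be upgraded to finite generation:

\begin{thm}\label{thm:notfg}
Let $V$ be the closed unit disc over $K$ and $U\subset V$ the closed disc of radius $|p|$. The image of $\pi_1(U)$ is not contained in any topologically finitely generated closed subgroup of $\pi_1(V)$.
\end{thm}

\section*{Outline}

In Section \ref{sec:prelim} we reduce to small affinoids and record a Schwarz lemma. In Section \ref{sec:purity} we prove Theorem \ref{thm:purity}. In Section \ref{sec:sep} we use it to construct short tuples of functions which separate the fibers of a cover. In Section \ref{sec:count} we count their jets and prove Theorem \ref{thm:main}. Section \ref{sec:appl} contains the applications, including Theorems \ref{thm:converse} and \ref{thm:notfg}.

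\section*{Additional notation}

Let $\varpi$ be a uniformizer of $K$ and $\kappa=\bF_q$ its residue field. Let $K_h\subset\bC_p$ be the unramified extension of degree $h$. Valuations are normalized by $v(p)=1$. A \emph{cover} is a finite \'etale morphism of constant degree, and need not be connected. For an affinoid algebra $A$ we write $A^\circ$ for the powerbounded elements and $\wt A=A^\circ/A^{\circ\circ}$.

A \emph{geometric point} $x$ of an affinoid is a continuous $K$-algebra map from its ring of functions to a complete algebraically closed extension $\Omega$ of $\bC_p$. For a cover $Y$, the fiber $Y_x$ is a finite set, and $1_y\in\Omega^{Y_x}$ denotes the characteristic function of $y\in Y_x$. We always take $n\geq2$. We write $a\ll b$ if $a\le Cb$ for a constant $C$ which depends on the morphism $U\to V$ at hand, but not on $n$ or on the cover.

\section{Preliminaries}\label{sec:prelim}

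In this section we reduce the problem to affinoids with coordinates. The main result is Proposition \ref{prop:reduction}.

\subsection{Relatively compact morphisms}

\begin{defn}\label{def:relcpt}
A morphism of affinoids $\Spa A'\to\Spa A$ is \emph{inner} if the image of $\wt A\to\wt{A'}$ is finite. A morphism $f\colon U\to V$ of rigid spaces is \emph{relatively compact} if $U$ is quasi-separated and is covered by finitely many affinoid opens, each of which maps by an inner morphism to an affinoid open of $V$.
\end{defn}

A morphism of affinoids is inner if and only if, on Berkovich spaces, its image lies in the interior $\Int(\Spa A)$ (cf.\ \cite[\S2.5]{Ber90}). Partially proper spaces have no boundary (cf.\ \cite{Tem00}), which gives the examples in the introduction.

\begin{lem}\label{lem:descent}
Let $W'\to W$ be a quasi-compact surjection of rigid spaces such that $W'\times_WW'$ has $s<\infty$ connected components. Then at most $(n!)^s$ isomorphism classes of covers of $W$ of degree $n$ have a given pullback to $W'$.
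\end{lem}

\begin{proof}
The map is a $v$-cover, so a cover of $W$ is determined by its descent datum (cf.\ \cite[Proposition 9.7, Lemma 15.6]{Sch17}). A descent datum on a given cover of $W'$ is an isomorphism between two covers of $W'\times_WW'$ of degree $n$. There are at most $n!$ of these on each component.
\end{proof}

We will apply this when $W'\times_WW'$ is Zariski open in a quasi-compact space. It then has finitely many connected components (cf.\ \cite{Con}).

\subsection{Small affinoids}

\begin{defn}\label{def:small}
An affinoid $K$-algebra is \emph{small} if it is connected and is finite \'etale over a rational localization of some $K\langle T_1,\ldots,T_d\rangle$.
\end{defn}

\begin{prop}\label{prop:reduction}
Let $f\colon U\to V$ be relatively compact and $Z\subset V$ Zariski closed. There are finitely many inner morphisms of affinoids $U_i\to V_i$, lying over $U\to V$, such that
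\begin{enumerate}[(1)]
\item $V_i$ is small and $\dim V_i\le\dim V$,
\item the preimage of $Z$ in $V_i$ is a (possibly empty) strict normal crossings divisor with principal components, and
\item the image of $\coprod U_i\to U$ contains $U\setminus f^{-1}(Z)$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $f$ is an inner morphism of affinoids. Apply resolution of singularities \cite{Tem18} to the reduced irreducible components of $V$ not contained in $Z$. This gives a projective morphism $V'\to V$ whose image contains $V\setminus Z$, such that $V'$ is smooth and the preimage of $Z$ is a strict normal crossings divisor. Put $U'=U\times_VV'$.

We work with the Berkovich spaces of $U'$ and $V'$, which are compact and good. As $V'\to V$ is proper, $U'$ maps into $\Int(V')$. A point of $\Int(V')$ has an open neighborhood which is \'etale over an affine space (cf.\ \cite[\S3.5]{Ber93}), and an \'etale morphism is finite between suitable open neighborhoods. So the point has arbitrarily small affinoid neighborhoods satisfying (1) and (2), and it lies in their interior. Every point of $U'$ has an affinoid neighborhood mapping into the interior of one of these. Finitely many such neighborhoods cover $U'$.
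\end{proof}

\subsection{A Schwarz lemma}\label{subsec:schwarz}

From now until the end of \S\ref{subsec:local}, we fix an inner morphism of affinoids $f\colon U\to V=\Spa A$, with $A$ small of dimension $d$.

Choose a finite injection $K\langle t_1,\ldots,t_d\rangle\hookrightarrow A$. Since $f$ is inner, there is a monic non-constant $P\in\cO_K[X]$ such that each $P(t_i)$ is topologically nilpotent on $U$. The substitution $t_i\mapsto P(t_i)$ is finite and injective, so we may assume that
\[
|t_i|\le\rho\ \text{ on }U,\qquad\text{for some }\rho\in[\,|p|,1).
\]
The ring $A^\circ$ is a normal domain, finite over $\cO_K\langle t\rangle$ (cf.\ \cite[\S6.4]{BGR}). Since $A$ is regular, it is projective over $K\langle t\rangle$. Put $\ft=(t_1,\ldots,t_d)A$.

\begin{lem}\label{lem:schwarz}
If $a\in A^\circ\cap\ft^m$, then $|a|\le\rho^m$ on $U$.
\end{lem}

\begin{proof}
Let $X^s+a_1X^{s-1}+\cdots+a_s$ be the characteristic polynomial of $a$ over $K\langle t\rangle$. Each $a_j$ lies in $\cO_K\langle t\rangle$ and vanishes to order at least $jm$ at the origin. So $|a_j|\le\rho^{jm}$ on $U$, and the roots have absolute value at most $\rho^m$.
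\end{proof}

\section{Almost purity at finite level}\label{sec:purity}

In this section we prove Theorem \ref{thm:purity}. Let $B$ be a finite \'etale $A$-algebra of degree $n$. Then $B^\circ$ is the integral closure of $A^\circ$ in $B$, and is finite over $A^\circ$.

\subsection{The different}

Put $\delta=p^{1+\lfloor\log_pn\rfloor}$.

\begin{lem}\label{lem:different}
If $b\in B$ satisfies $\tr(bB^\circ)\subset A^\circ$, then $\delta b\in B^\circ$.
\end{lem}

\begin{proof}
By normality it suffices to check this at the height one primes of $B^\circ$ containing $p$. These lie over height one primes of $A^\circ$. After completion we have an extension $E/F$ of complete discretely valued fields of degree $s\le n$, with $\tr_{E/F}(b\cO_E)\subset\cO_F$. If $\delta b\notin\cO_E$, then $\delta^{-1}\in b\cO_E$. But $\tr_{E/F}(\delta^{-1})=s/\delta$ is not integral.
\end{proof}

\subsection{The perfectoid cover}

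With $T_1,\ldots,T_d$ as in Definition \ref{def:small}, put
\[
R=A\,\wh\otimes_{K\langle T\rangle}\,\bC_p\langle T_1^{1/p^\infty},\ldots,T_d^{1/p^\infty}\rangle .
\]
This is finite \'etale over a rational localization of a perfectoid algebra, so it is perfectoid (cf.\ \cite[Theorems 6.3 and 7.9]{Sch12}). Lift a $\kappa$-basis of $\cO_{\bC_p}/\varpi$ containing $1$, and multiply the lifts by the monomials in $T$ with exponents in $\bZ[\frac1p]\cap[0,1)$. We obtain elements $w_\alpha\in R^\circ$, with $w_0=1$, and a decomposition of Banach $A$-modules
\[
R=\wh{\bigoplus}_\alpha A\,w_\alpha .
\]
For a finite projective $A$-module $M$, let $\pr_\alpha\colon M\otimes_AR\to M$ be the coefficient of $w_\alpha$. Since $R^\circ$ is bounded, there is an integer $c_1\geq0$ with
\begin{equation}\label{eq:bounded}
p^{c_1}\pr_\alpha(R^\circ)\subset A^\circ\quad\text{for all }\alpha .
\end{equation}
The constant $c_1$ does not involve $B$.

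\begin{proof}[Proof of Theorem \ref{thm:purity}]
Put $S=B\otimes_AR$. The maps $\pr_\alpha\colon S\to B$ are $B$-linear and commute with traces. For $s\in S^\circ$ and $b\in B^\circ$ we therefore get from \eqref{eq:bounded}
\[
\tr\bigl(b\,\pr_\alpha(s)\bigr)=\pr_\alpha\bigl(\tr(bs)\bigr)\in p^{-c_1}A^\circ .
\]
So Lemma \ref{lem:different} gives
\begin{equation}\label{eq:coeff}
p^{c_1}\delta\,\pr_\alpha(S^\circ)\subset B^\circ\quad\text{for all }\alpha.
\end{equation}

By almost purity \cite[Theorem 7.9]{Sch12}, $S^\circ$ is almost finite \'etale over $R^\circ$. In particular $pe_B$ is a finite sum $\sum_is_i\otimes s_i'$ in $S\otimes_RS=(B\otimes_AB)\otimes_AR$, with $s_i,s_i'\in S^\circ$. Expand $s_i'=\sum_\alpha\pr_\alpha(s_i')w_\alpha$, move $w_\alpha$ to the first factor and apply $\pr_0$. This gives a convergent sum
\[
pe_B=\sum_{i,\alpha}\pr_0(w_\alpha s_i)\otimes\pr_\alpha(s_i')\quad\text{in }B\otimes_AB .
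\]
By \eqref{eq:coeff}, each term multiplied by $(p^{c_1}\delta)^2$ lies in the image of $B^\circ\otimes_{A^\circ}B^\circ$. This image is an open subgroup, hence closed. So we may take $c_0=2c_1+3$.
\end{proof}

We will use the theorem in the following form.

\begin{cor}\label{cor:dual}
There are finitely many $\beta_i,\beta_i'\in B^\circ$ such that
\begin{equation}\label{eq:dual}
p^{c(n)}b=\sum_i\tr(b\beta_i')\,\beta_i
\end{equation}
for every $A$-algebra $A_1$ and every $b\in B\otimes_AA_1$. In particular, for $Y=\Spa B$ and a geometric point $x$ of $V$, the $\cO_\Omega$-span of the $\beta_i$ in $\cO_\Omega^{Y_x}$ contains $p^{c(n)}\cO_\Omega^{Y_x}$.
\end{cor}

\begin{proof}
Write $p^{c(n)}e_B=\sum\beta_i\otimes\beta_i'$. The identity can be checked after splitting $B$, where it is clear. For the last claim take $b=1_y$.
\end{proof}

\begin{rem}
The loss must grow with $n$. For $A=K\langle T^{\pm1}\rangle$ and $B=A[z]/(z^n-T)$, the ring $B^\circ$ is free on $1,z,\ldots,z^{n-1}$ and $e_B=\frac1n\sum_iz^i\otimes z^{-i}$.
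\end{rem}

\section{Separating tuples}\label{sec:sep}

We have no bound on the number of elements $\beta_i$ in Corollary \ref{cor:dual}. The purpose of this section is to replace them by a short tuple, at the cost of allowing polynomial expressions. We keep the notation $B$ and $Y=\Spa B$, and put
\[
c=c(n),\qquad r=\lceil\log_2n\rceil,\qquad \tau=4cr^2 .
\]
So $\tau\ll(\log n)^3$.

\begin{defn}
A tuple $b=(b_1,\ldots,b_k)$ in $B^\circ$ is \emph{separating} if for every geometric point $x$ of $U$ and every $y\in Y_x$, there is $F\in\cO_\Omega[X_1,\ldots,X_k]$ with $F(b)=p^\tau1_y$ on $Y_x$.
\end{defn}

\begin{prop}\label{prop:sep}
There is $k=k(n)\ll(\log n)^2$ such that every finite \'etale $A$-algebra of degree $n$ has a separating tuple of length $k$.
\end{prop}

The proof has two steps. We first show that $r$ generic elements work at any single point. We then show that $d+1$ specializations of them, over a small unramified extension, are enough for all points of $U$.

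\subsection{Generic tuples in one fiber}

Let $\cO'$ be a rank one valuation ring over $\bZ_p$ with infinite residue field, and $\Sigma$ a finite set. For a finitely generated submodule $M\subset\cO'[\frac1p]^\Sigma$ of full rank, let $\iota(M)$ be the valuation of the determinant of a basis.

\begin{lem}\label{lem:conductor}
Let $\cA\subset\cO'^{\,\Sigma}$ be a subalgebra which is a finitely generated module of full rank. There are real numbers $\tau_y\geq0$ with $\sum_y\tau_y\le2\iota(\cA)$, such that $z1_y\in\cA$ whenever $v(z)\geq\tau_y$.
\end{lem}

\begin{proof}
Let $\cA^*\supset\cO'^{\,\Sigma}$ be the dual lattice for the standard pairing, and put $\tau_y=-\min_{\xi\in\cA^*}v(\xi_y)$. The last claim holds because $\cA^{**}=\cA$. As the residue field is infinite, a single $\xi\in\cA^*$ attains all these minima. Since $\cA$ is a ring, $\xi\cA\subset\cA^*$. Hence $\iota(\cA)-\sum\tau_y\geq-\iota(\cA)$.
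\end{proof}

With $\beta_i$ as in Corollary \ref{cor:dual}, introduce variables $\nu=(\lambda,\mu)$ and set
\[
b_j(\lambda)=\sum_i\lambda_{ji}\beta_i\quad(1\le j\le r),\qquad
F_a(\nu)=\sum_{\gamma\in\{0,\ldots,n-1\}^r}\mu_{a\gamma}\,b(\lambda)^\gamma\quad(1\le a\le n).
\]
These are polynomials with coefficients in $B^\circ$. For a geometric point $x$, let $\Phi_x$ be the $n\times n$ matrix over $\cO_\Omega[\nu]$ formed by the values of the $F_a$ on $Y_x$. We denote Gauss norms by $\|\cdot\|$.

\begin{lem}\label{lem:generic}
\begin{enumerate}[(1)]
\item We have $\|\det\Phi_x\|\geq|p|^{ncr}$.
\item If $\nu_0$ has coordinates in $\cO_\Omega$ and $|\det\Phi_x(\nu_0)|=\|\det\Phi_x\|$, then the span of the $F_a(\nu_0)$ contains $p^\tau\cO_\Omega^{Y_x}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cO'$ be the valuation ring of the Gauss norm on $\Omega(\lambda)$. For a nonempty $\Sigma\subset Y_x$, let $\cA_\Sigma\subset\cO'^{\,\Sigma}$ be the algebra generated by the $b_j(\lambda)$. It is spanned by the monomials $b(\lambda)^\gamma$ above, and is the projection of $\cA:=\cA_{Y_x}$.

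\emph{Step 1: $\cA_\Sigma$ has full rank and $\iota(\cA_\Sigma)\le cr|\Sigma|$.} Choose an injection $(\epsilon_1,\ldots,\epsilon_r)\colon Y_x\to\{0,1\}^r$. By Corollary \ref{cor:dual} there is an $\cO_\Omega$-point $\lambda_0$ with $b_j(\lambda_0)=p^c\epsilon_j$. Each $p^{cr}1_y$ is then a product of $r$ factors, the $j$-th being $b_j(\lambda_0)$ or $p^c-b_j(\lambda_0)$. So some maximal minor of the matrix of monomials on $\Sigma$ has valuation at most $cr|\Sigma|$ at $\lambda_0$. The same then holds for its Gauss valuation.

\emph{Step 2: $\cA$ contains $p^\tau1_y$ for all $y\in Y_x$.} By Step 1 and Lemma \ref{lem:conductor}, fewer than half of the points $y$ of a nonempty $\Sigma$ have $p^{4cr}1_y\notin\cA_\Sigma$. Put $\Sigma_0=Y_x$, and let $\Sigma_{j+1}$ be the set of such points in $\Sigma_j$. Then $\Sigma_r=\emptyset$.

We show by induction that $p^{4crj}1_{\Sigma_j}\in\cA$. This is clear for $j=0$; assume it for $j$. For $y\in\Sigma_j\setminus\Sigma_{j+1}$, lift $p^{4cr}1_y\in\cA_{\Sigma_j}$ to $\cA$ and multiply the lift by $p^{4crj}1_{\Sigma_j}$. We obtain
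\[
p^{4cr(j+1)}1_y\in\cA .
\]
Subtracting these elements from $p^{4cr(j+1)}1_{\Sigma_j}$ completes the induction. Every $y$ is treated for some $j\le r-1$, which proves Step 2.

\emph{Step 3.} Over the valuation ring of the Gauss norm on $\Omega(\nu)$, the $F_a$ are generic combinations of generators of the base change of $\cA$. So they form a basis of it. Step 1 now gives (1), and Step 2 gives
\[
\|\adj\Phi_x\|\le|p|^{-\tau}\|\det\Phi_x\| .
\]
Specializing to $\nu_0$ does not increase the left-hand side, and by assumption does not change the right-hand side. Hence $p^\tau\Phi_x(\nu_0)^{-1}$ is integral, which is (2).
\end{proof}

\subsection{Specialization}

The next lemma is the construction of a reduction of an ideal by Northcott--Rees \cite{NR}, with a bound on the size of the residue field which it requires.

\begin{lem}\label{lem:special}
For $D\geq2$ there is $h=h(D)\ll\log D$ with the following property. Let $\Delta\in pA^\circ[\nu]$ be a polynomial, in any finite number of variables, of total degree at most $D$. Assume that $\|\Delta(x)\|\geq|p|^D$ at every geometric point $x$ of $U$. Then there are points $\nu_0,\ldots,\nu_d$ with coordinates in $\cO_{K_h}$ such that
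\[
\max_j|\Delta(\nu_j)(x)|=\|\Delta(x)\|\quad\text{at every geometric point $x$ of $U$.}
\]
\end{lem}

\begin{proof}
Put $\fa=(p,t_1,\ldots,t_d)\subset A^\circ$ and choose $s\ll D$ with $\rho^s<|p|^D$. Let $I\subset\fa$ be the ideal generated by $\fa^s$ and the coefficients of $\Delta$. The exceptional divisor of the blow-up of $\Spec A^\circ$ along $I$ is projective over the finite ring $A^\circ/I$. It has pure dimension $d$, as $A^\circ$ is a domain, finite and torsion free over $\cO_K\langle t\rangle$. Let $E$ be its reduced subscheme, base changed to $\overline\kappa$. Since
\[
\length(A^\circ/I^j)\le\length(A^\circ/\fa^{sj})\ll(sj)^{d+1},
\]
the degree of $E$ with respect to $\cO(1)$ is at most $e$, for some $e\ll D^{d+1}$ depending only on $D$. Choose $h\ll\log D$ with $q^h>De$.

The coefficients of $\Delta$ give sections of $\cO(1)$. Let $\Bs\subset E$ be their common zero locus, and $E_0$ the union of the components of $E$ not contained in $\Bs$. Suppose we have constructed $E_j$, empty or of pure dimension $d-j$, of degree at most $e$, and with no component in $\Bs$. It has at most $e$ components. For each of them, those $\nu$ for which $\Delta(\nu)$ vanishes identically on it lie on a hypersurface of degree at most $D$. As $q^h>De$, some $\bF_{q^h}$-point avoids all these hypersurfaces. Lift it to $\nu_j$. Let $E_{j+1}$ be the union of those components of $E_j\cap\{\Delta(\nu_j)=0\}$ which are not contained in $\Bs$. By B\'ezout's theorem its degree is at most $e$, so the construction continues, and $E_{d+1}=\emptyset$.

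Now let $x$ be a geometric point of $U$. By the choice of $s$, the ideal $I\cO_\Omega$ is generated by a coefficient of $\Delta$. It is nonzero and proper. So $x$ lifts to an $\cO_\Omega$-point of the blow-up, whose closed point $\xi$ lies in $E\setminus\Bs$. If all the sections $\Delta(\nu_j)$ vanished at $\xi$, then $\xi$ would lie in $E_{d+1}$. Hence some $\Delta(\nu_j)$ generates $I\cO_\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sep}]
Take $\Delta=p\det\bigl(\tr(F_aF_{a'})\bigr)\in pA^\circ[\nu]$, so that $\Delta(x)=p(\det\Phi_x)^2$. Its total degree is at most $2n(1+rn)$. By Lemma \ref{lem:generic}(1), Lemma \ref{lem:special} applies with some $D\ll n^3$ depending only on $n$. We get points $\nu_l=(\lambda_l,\mu_l)$ for $0\le l\le d$, defined over $\cO_{K_h}$ with $h\ll\log n$.

Expand the $(d+1)r$ elements $b_j(\lambda_l)\in B^\circ\otimes_{\cO_K}\cO_{K_h}$ in a basis of $\cO_{K_h}$ over $\cO_K$. The coefficients are $k=(d+1)rh$ elements of $B^\circ$, and every $F_a(\nu_l)$ is a polynomial in them over $\cO_{K_h}$. By Lemma \ref{lem:generic}(2) they form a separating tuple.
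\end{proof}

\section{The finiteness theorem}\label{sec:count}

We continue with the same notation. Put $N=3\tau+1$, and let $m$ be the least integer with $\rho^m\le|p|^N$. Thus $N,m\ll(\log n)^3$. For a finite \'etale $A$-algebra $B$, define its \emph{algebra of jets} and its \emph{order of integral jets} by
\[
J(B)=B/\ft^mB,\qquad\Lambda(B)=\operatorname{im}\bigl(B^\circ\to J(B)\bigr).
\]
Then $\Lambda(B)$ is an $\cO_K$-lattice in $J(B)$. If $B$ has degree $n$, its rank is
\begin{equation}\label{eq:rank}
g=n\dim_K(A/\ft^m)\ll nm^d .
\end{equation}

\subsection{Recovering a cover from jets}

Let $B_1$ and $B_2$ be finite \'etale $A$-algebras of degree $n$. Write $Y_i=\Spa B_i$, and let $\tr_i$ be the trace of $B_i$ over $A$.

\begin{lem}\label{lem:traces}
Let $b^{(1)}$ and $b^{(2)}$ be separating tuples of length $k$ in $B_1^\circ$ and $B_2^\circ$. Suppose that for every monomial $G$ in $k$ variables
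\[
\bigl|\tr_1G(b^{(1)})-\tr_2G(b^{(2)})\bigr|\le|p|^N\quad\text{on }U.
\]
Then $f^*Y_1\cong f^*Y_2$.
\end{lem}

\begin{proof}
Fix a geometric point $x$ of $U$, and map both fibers to $\cO_\Omega^k$ by the tuples. We write $G(y)$ for the value of a polynomial $G$ at the image of $y$. Two distinct points of the same fiber have distance at least $|p|^\tau$, since an integral polynomial takes the values $p^\tau$ and $0$ at them.

Let $y\in Y_{1,x}$, and choose $F\in\cO_\Omega[X]$ equal to $p^\tau1_y$ on $Y_{1,x}$. The assumption, applied to $FG$ by linearity, gives
\begin{equation}\label{eq:moments}
\sum_{z\in Y_{2,x}}F(z)G(z)\equiv p^\tau G(y)\pmod{p^N}\quad\text{for all }G\in\cO_\Omega[X].
\end{equation}
Taking $G=1$ we find $z\in Y_{2,x}$ with $v(F(z))\le\tau$. Choose $H\in\cO_\Omega[X]$ equal to $p^\tau1_z$ on $Y_{2,x}$, and take $G=(X_j-X_j(y))H$ in \eqref{eq:moments}. We obtain
\[
v\bigl(X_j(z)-X_j(y)\bigr)\geq N-2\tau=\tau+1\quad\text{for all }j.
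\]
So $z$ is within $|p|^{\tau+1}$ of $y$. By the first paragraph, $y\mapsto z$ is injective, hence a bijection between the fibers, and every other pair $(y,z')$ has distance at least $|p|^\tau$.

It follows that the continuous function $\max_j|b_j^{(1)}-b_j^{(2)}|$ on the Berkovich space of $f^*Y_1\times_Uf^*Y_2$ takes no value strictly between $|p|^{\tau+1}$ and $|p|^\tau$. The locus where it is at most $|p|^{\tau+1}$ is therefore open and closed. Its two projections are finite \'etale and bijective on geometric fibers, so it is the graph of an isomorphism.
\end{proof}

\begin{prop}\label{prop:jets}
Let $\theta\colon J(B_1)\to J(B_2)$ be an isomorphism of $A$-algebras. Let $b^{(1)},b^{(2)}$ be separating tuples of length $k$ whose jets satisfy $\theta(b_j^{(1)})-b_j^{(2)}\in p^N\Lambda(B_2)$ for all $j$. Then $f^*Y_1\cong f^*Y_2$.
\end{prop}

\begin{proof}
Choose $b_j'\in b_j^{(2)}+p^NB_2^\circ$ with jet $\theta(b_j^{(1)})$, and let $G$ be a monomial. Since $\theta$ preserves traces, $\tr_1G(b^{(1)})-\tr_2G(b')$ lies in $A^\circ\cap\ft^m$. By Lemma \ref{lem:schwarz} it is bounded by $|p|^N$ on $U$. Moreover $\tr_2G(b')-\tr_2G(b^{(2)})\in p^NA^\circ$. So Lemma \ref{lem:traces} applies.
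\end{proof}

\subsection{Denominators of jets}

To count jets we have to confine them to a lattice which does not depend on the cover. This is a second application of Theorem \ref{thm:purity}.

\begin{lem}\label{lem:denom}
There is an integer $c'\ll m\log n$, depending only on $n$, such that $p^{c'}\theta(\Lambda(B_1))\subset\Lambda(B_2)$ for all $B_1,B_2$ of degree $n$ and every isomorphism of $A$-algebras $\theta\colon J(B_1)\to J(B_2)$.
\end{lem}

\begin{proof}
Put $B_{12}=B_1\otimes_AB_2$, which has degree $n^2$. The graph of $\theta$ is an idempotent $\epsilon\in J(B_{12})$, and
\[
\theta(b)=\tr_{B_{12}/B_2}\bigl(\epsilon\,(b\otimes1)\bigr).
\]
This trace sends $B_{12}^\circ$ to $B_2^\circ$, so it is enough to show that $p^{c'}\epsilon\in\Lambda(B_{12})$.

Let $A_0=(A/\ft)_{\mathrm{red}}$, a finite product of finite extensions of $K$. Choose an integer $c_2\geq0$ such that $p^{c_2}A_0^\circ$ lies in the image of $A^\circ$, and put $c_3=c(n^2)+c_2$. Apply \eqref{eq:dual} for $B_{12}$ to the image of $\epsilon$ in $B_{12}\otimes_AA_0$. The traces which occur are traces of powerbounded elements, so they lie in $A_0^\circ$. Hence there is $w\in p^{-c_3}\Lambda(B_{12})$ which has the same image as $\epsilon$.

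The kernel of $A/\ft^m\to A_0$ has vanishing $s$-th power for some $s\ll m$, so $(w-\epsilon)^s=0$. Let $P\in\bZ[X]$ be the polynomial of degree less than $2s$ with $P\equiv0\bmod X^s$ and $P\equiv1\bmod(X-1)^s$. Then $P(w)=\epsilon$, and we may take $c'=2sc_3$.
\end{proof}

\subsection{The local count}\label{subsec:local}

\begin{prop}\label{prop:local}
For the inner morphism $f\colon U\to V$ fixed in \S\ref{subsec:schwarz}, we have $\log N_f(n)\ll n(\log n)^{3d+6}$.
\end{prop}

\begin{proof}
The algebra $J(B)$ is finite \'etale over $A/\ft^m$, so it is determined by $B\otimes_AA_0$. The absolute Galois groups of the factors of $A_0$ are topologically finitely generated \cite[Theorem 7.4.1]{NSW}. Hence the number of isomorphism classes of $J(B)$ is at most a fixed power of $n!$.

Fix one class, and an algebra $B_0$ which gives rise to it. Write $\Lambda_0=\Lambda(B_0)$. For each $B$ giving the same class, choose an identification $J(B)=J(B_0)$ and a separating tuple of length $k$ (cf.\ Proposition \ref{prop:sep}). By Lemma \ref{lem:denom},
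\[
p^{c'}\Lambda_0\subset\Lambda(B)\subset p^{-c'}\Lambda_0 .
\]
So the jets of the tuple define an element of the finite set $(p^{-c'}\Lambda_0/p^{N+c'}\Lambda_0)^k$. By Proposition \ref{prop:jets}, this element determines $f^*\Spa B$ up to isomorphism. By \eqref{eq:rank}, the logarithm of the cardinality of this set is
\[
\ll k\,g\,(N+2c')\ll(\log n)^2\cdot n(\log n)^{3d}\cdot(\log n)^4 .\qedhere
\]
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: The upper bound.} Apply Proposition \ref{prop:reduction} with $Z=\emptyset$, and let $f_i\colon U_i\to V_i$ be the resulting morphisms. Lemma \ref{lem:descent} for $\coprod U_i\to U$ gives
\[
N_f(n)\le(n!)^s\prod_iN_{f_i}(n),
\]
with $s$ independent of $n$. We conclude by Proposition \ref{prop:local}.

\emph{Step 2: The lower bound.} The covers which come from $K$ are enough. Let $F$ be the residue field of a classical point of $U$, and put $e=[F:K]$ and $j=\lfloor n/p\rfloor$. By local class field theory, $K_j$ carries at least $p^j$ torsors under $\bZ/p$. Base change to $K_j\otimes_KF$ has kernel of order at most $e$.

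Each resulting torsor is an \'etale $F$-algebra with at most $pe$ factors. Such an algebra receives at most $j^{pe}$ maps of $F$-algebras from $K_j\otimes_KF$, and for each of them it has at most $(p!)^e$ torsor structures. So we get at least $p^j/(e\,j^{pe}(p!)^e)$ isomorphism classes of $F$-algebras of degree $pj$. Adding $n-pj$ trivial sheets gives the lower bound in (1).

\emph{Step 3: Branched covers.} By Proposition \ref{prop:reduction} and Lemma \ref{lem:descent}, we may assume that $f$ is an inner morphism of affinoids, $V=\Spa A$ is small, and $Z$ is a strict normal crossings divisor whose components have equations $z_1,\ldots,z_s$. Put
\[
V_1=\Spa A[z_1^{1/n!},\ldots,z_s^{1/n!}],\qquad U_1=U\times_VV_1 .
\]
A cover of $V\setminus Z$ extends to a finite normal $V$-space by \cite[Theorem 1.6]{Han}, and so comes from a finite $A$-algebra. If its degree is $n$, then by Abhyankar's lemma \cite[Expos\'e XIII, \S5]{SGA1} its pullback extends to a cover of $V_1$. The morphism $U_1\to V_1$ is inner because $V_1\to V$ is finite. By Step 1, the covers in question therefore fall into finitely many classes over the preimage of $V\setminus Z$ in $U_1$. Another application of Lemma \ref{lem:descent} proves (2).
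\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Relative compactness in terms of covers}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
In view of Theorem \ref{thm:main}, we only need to show that $N_f(p)$ is infinite if $f$ is not inner. In that case there are $a\in\cO(V)^\circ$ and a point $x$ of the Shilov boundary of $U$ such that the reduction of $a(x)$ is transcendental over $\kappa$.

Let $F$ be the completed residue field at $x$. It is discretely valued, and its residue field is finitely generated over $\kappa$. It contains the completion $F_0$ of $K(a)$ for the Gauss norm. The finite subextensions of $F/F_0$ have bounded ramification index and residue degree, so the algebraic closure of $F_0$ in $F$ is finite over $F_0$. Hence $F_0^\times/(F_0^\times)^p\to F^\times/(F^\times)^p$ has finite kernel.

The element $\varpi$ is a uniformizer of $F_0$, so a $p$-th power in $F_0$ which is $1$ modulo $\varpi$ is $1$ modulo $\varpi^2$. The units $1+\varpi a^j\in\cO(V)^\times$, for $j\geq1$, therefore have distinct classes in $F_0^\times/(F_0^\times)^p$. They give infinitely many $\mu_p$-torsors over $F$. An \'etale algebra has only finitely many torsor structures, so $N_f(p)=\infty$.
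\end{proof}

\begin{rem}
Theorem \ref{thm:main} fails over $\bC_p$. Let $V$ be the closed unit disc and $U$ a closed subdisc of radius $\rho\in(|p|,1)$ about the origin. If a unit $u$ is a $p$-th power on $U$, then $|tu'/u|\le|p|$. So the units $1+at$ with $|p|/\rho<|a|<1$ give distinct $\mu_p$-torsors on $U$ for distinct values of $|a|$.
\end{rem}

\subsection{Proper and partially proper spaces}

Taking $f$ to be the identity in Theorem \ref{thm:main}, we get:

\begin{cor}\label{cor:proper}
Let $X$ be a proper rigid space over $K$ and $X^0\subset X$ a connected Zariski open subset. Then $\pi_1(X^0)$ has finitely many open subgroups of each index.
\end{cor}

For partially proper spaces, finiteness is replaced by compactness.

\begin{cor}[Montel theorem for local systems]\label{cor:montel}
Let $V$ be a partially proper rigid space over $K$ which is an increasing union of quasi-compact opens $U_1\subset U_2\subset\cdots$. Every sequence of $\bZ_p$-local systems of rank $s$ on $V$ has a subsequence $(\bL_j)$ which converges to a $\bZ_p$-local system $\bL$ in the following sense: for each $i$, we have $(\bL_j/p^i)|_{U_i}\cong(\bL/p^i)|_{U_i}$ for all large $j$.
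\end{cor}

\begin{proof}
Each $U_i$ is relatively compact in a quasi-compact open of $V$. By Theorem \ref{thm:main}, the $\mathrm{GL}_s(\bZ/p^i)$-torsors on $V$ give finitely many covers of $U_i$. They also give finitely many torsors, since each of these covers has a finite automorphism group. By a diagonal argument we may assume that $(\bL_j/p^i)|_{U_i}$ is isomorphic to a fixed $\mathbb{M}_i$ for all $j\geq i$. Choose isomorphisms $(\mathbb{M}_{i+1}/p^i)|_{U_i}\cong\mathbb{M}_i$. They glue the $\mathbb{M}_i$ to the required $\bL$.
\end{proof}

\subsection{Failure of local finite generation}

\begin{proof}[Proof of Theorem \ref{thm:notfg}]
Let $t$ be the coordinate on $V$. For $j\geq1$, let $\psi_j\colon\pi_1(V)\to\bZ_p(1)$ be a Kummer cocycle of the unit $u_j=1+pt^j$. Suppose the image of $\pi_1(U)$ lies in the closed subgroup $H$ generated by $g_1,\ldots,g_s$. There are $a_1,\ldots,a_{s+1}\in\bZ_p$, not all zero, such that the cocycle $\sum a_j\psi_j$ vanishes at every $g_i$. It then vanishes on $H$. Hence $u=\prod u_j^{a_j}$ is a $p^l$-th power in $\cO(U)$ for every $l$.

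Let $j$ be minimal with $a_j\neq0$, so that $u=1+pa_jt^j+\cdots$. Dividing a $p^l$-th root of $u$ by its value at the origin, we obtain a root of the form
\[
1+p^{1-l}a_jt^j+\cdots\in\cO(U).
\]
It has absolute value $1$ on $U$, so $|p^{1-l+j}a_j|\le1$. This is false for large $l$.
\end{proof}

\end{document}
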